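# Voiculescu's four free entropy dimensions are pairwise different

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct $n$ semicircular elements whose non-microstates free entropy is arbitrarily close to its maximum, although they generate a Connes-embeddable, strongly 1-bounded von Neumann algebra. For this tuple $\chi=-\infty<\chi^*$ and $\delta_0=1<n=\delta^*$. The same construction shows that each inequality in $\delta_0\le\delta\le\delta^*\le\delta^\star$ can be strict, already for two variables. The proof treats free Fisher information as a matrix denoising error, and uses a multivariable version of the Bercovici–Voiculescu perturbation theorem.

## 1. Introduction

Let $X=(X_1,\dots,X_n)$ be self-adjoint elements of a tracial von Neumann algebra. Let $S$ be a standard free semicircular family, free from $X$, and put
$$Y(t)=X+\sqrt t\,S .$$

A *microstate* for $X$ is a tuple of Hermitian $N\times N$ matrices, with norms below a fixed cutoff $R>\max_i\|X_i\|$, whose moments approximate those of $X$. The microstates free entropy $\chi(X)$ is the infimum, over all accuracies, of $\limsup_N(N^{-2}\log\operatorname{vol}+\frac n2\log N)$, where vol is the Hilbert–Schmidt volume of the set of microstates [V2].

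The *conjugate variables* $\xi_i\in L^2(W^*(Y))$ of a tuple $Y$ are defined by $\tau(\xi_iP(Y))=(\tau\otimes\tau)(\partial_iP(Y))$ for all polynomials $P$, where $\partial_i$ is the free difference quotient. The free Fisher information is $\Phi^*(Y)=\sum_i\|\xi_i\|_2^2$. The non-microstates free entropy [V5] is
$$\chi^*(X)=\frac n2\log(2\pi e)-\frac12\int_0^\infty\Big(\Phi^*(Y(t))-\frac n{1+t}\Big)dt .$$

These quantities give four free entropy dimensions [V2, V3, Vs, CS]:
$$\delta_0(X)=n+\limsup_{t\to0}\frac{\chi(Y(t):S)}{|\log\sqrt t|},\qquad \delta(X)=n+\limsup_{t\to0}\frac{\chi(Y(t))}{|\log\sqrt t|},$$
$$\delta^*(X)=n-\liminf_{t\to0}\frac{\int_t^1\Phi^*(Y(s))\,ds}{|\log t|},\qquad \delta^\star(X)=n-\liminf_{t\to0}t\,\Phi^*(Y(t)).$$
Here $\chi(\,\cdot:S)$ is the entropy in the presence of $S$. Biane, Capitaine and Guionnet [BCG] proved $\chi\le\chi^*$, so
$$\delta_0\le\delta\le\delta^*\le\delta^\star\le n. \tag{1}$$
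Voiculescu's unification problem asks whether the two approaches agree [Vs]. The question whether $\delta$ and $\delta_0$ differ is recorded in [Vs, §2.4].

### Previous results

The two entropies agree for one variable and for regular convex potentials [D, J1]. A tuple that is not Connes-embeddable has no microstates, so the comparison is of interest only for embeddable tuples.

In September 2026 OpenAI [O1] constructed a tuple with $-\infty<\chi\le\chi^*-\frac12$, with the explicit choice $n=2^{64}+1$. Jekel [J2] gave a variant for $n$ above about $5.5\times10^{15}$. In these examples $\chi$ is finite, so all four dimensions equal $n$. The paper [O2] shows that each dimension depends on the choice of generators, which does not separate them on a fixed tuple.

To my knowledge, no embeddable tuple was known for which two of the dimensions differ, or for which $\chi=-\infty<\chi^*$. Nor was an embeddable pair with $\chi\ne\chi^*$ known.

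### New results

Write $h$ for the 1-bounded entropy of Jung and Hayes [Ju2, H]; its definition is recalled in Section 6.

**Theorem A.** *Let $n\ge2$ and $\varepsilon>0$. There is an $n$-tuple $X$ of standard semicircular elements such that $M=W^*(X)$ is Connes-embeddable and:*

1. *$\chi^*(X)>\frac n2\log(2\pi e)-\varepsilon$, and hence $\delta^*(X)=\delta^\star(X)=n$;*
2. *$h(M)=0$, $\delta_0(X)=1$ and $\chi(X)=-\infty$;*
3. *$n-\varepsilon<\delta(X)<n$.*

**Theorem B.** *For every $n\ge2$ there is a Connes-embeddable $n$-tuple with $\delta^*(X)<\delta^\star(X)=n$.*

Thus no two of the four dimensions in (1) coincide on all embeddable pairs.

**Corollary C.** *Let $X$ be the tuple constructed for Theorem A.*

*(a) For $t>0$ both entropies of $Y(t)$ are finite, and $\chi^*(Y(t))-\chi(Y(t))\to\infty$ as $t\to0$. So arbitrarily large finite gaps occur for every $n\ge2$, the optimal range.*

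*(b) For $n=2$, Voiculescu's free mutual information $i^*(W^*(X_2),W^*(X_1))$ is infinite, while $\chi^*(X_1)+\chi^*(X_2)-\chi^*(X_1,X_2)<\varepsilon$.*

### Method and credits

Pourkamali, Barbier and Macris [PBM] study the denoising of one rotation-invariant matrix. They express the error of the best spectral estimator through free Fisher information, and integrate over the noise level to obtain free entropy. We use their dictionary in the opposite direction, for several matrices.

Let $E_t$ be the conditional expectation onto $W^*(Y(t))$. By [V5, Cor. 3.9], if $Y_j=Z+\sqrt s\,S'$ with $S'$ standard semicircular and free from $Z$ and the other $Y_i$, then
$$\xi_j=s^{-1/2}E_{W^*(Y)}S' . \tag{2}$$
In particular
$$\sum_i\|X_i-E_tX_i\|_2^2=nt-t^2\,\Phi^*(Y(t)).$$
So $\chi^*$ is large when functions of the data denoise badly. We design a signal that has very few microstates and yet is hard to denoise at every noise level.

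In matrix terms, $X_1$ is diagonal and the other $X_j$ are Gaussian with a singular variance profile. If $X_1$ is known exactly, the noise on the other coordinates can be removed completely [MS, Thm. 2.1]. Our main estimate, Proposition 2, says that when $X_1$ is also noisy, the data have a second explanation in which the noise is far larger than $t$.

That singular bimodules force small microstate spaces is due to Voiculescu [V3] and Hayes [H]. Controlling Fisher information through small cumulants is the method of [O1, J2]; here small cumulants instead give an exact free deconvolution. Theorem 1 extends a one-variable theorem of Bercovici and Voiculescu [BV], and its last two steps follow [GS, GM]. Section 7 is a quantitative form of the rank argument of [CS].

We use the standard calculus of scalar and operator-valued free cumulants [MiS].

## 2. The construction

Fix $a>0$, an integer $L\ge10$ and a large integer $\ell_0$. For $k\ge0$ put
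$$\ell_k=L^k\ell_0,\qquad D_k=2^{\ell_k},\qquad t_k=D_k^{-1/6},\qquad \epsilon_k=D_k^{-a},\qquad v_k=\prod_{j<k}\epsilon_j .$$
Then $v_0=1$, and $v_k\ge D_{k-1}^{-2a}$ for $k\ge1$. We always take $\ell_0$ so large that
$$640D_0^{-1/12}+32nD_0^{-5/12}\le\tfrac1{100}. \tag{3}$$

**The profile.** Let $K=\{\pm1\}^{\mathbb N}$, a compact group with Haar measure $dx$. Write $|G|$ for the Haar measure of $G\subset K$. Define sign functions
$$\omega_k(x)=x_{9\ell_k+1}\prod_{i=1}^{4\ell_k}\max(x_{\ell_k+2i-1},x_{\ell_k+2i}).$$
The function $\omega_k$ has mean zero and depends only on coordinates in $(\ell_k,10\ell_k]$. Since $\max(x,y)=\frac12(1+x+y-xy)$, all its Fourier coefficients have modulus at most $D_k^{-4}$.

Let
$$\sigma_k=\prod_{j<k}\big(1+(1-\epsilon_j)\omega_j\big)\ \ge\ v_k .$$
This is a probability density depending on the first $\ell_k$ coordinates. Let $\mu=\lim_k\sigma_k\,dx$, a product measure over disjoint blocks of coordinates. It satisfies $\mu(\omega_k=-1)=\epsilon_k/2$.

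**The tuple.** Let $A=L^\infty(K)$ and $\eta(f)=\mu*f$. The map $\eta$ is normal, unital, completely positive and symmetric for the trace. By [S] there is a tracial von Neumann algebra $M$ generated by $A$ and an $A$-valued semicircular family $X_2,\dots,X_n$ with
$$E_A(X_ifX_j)=\delta_{ij}\,\eta(f).$$
Since $\eta(1)=1$, each $X_j$ is standard semicircular.

Let $F:[0,1]\to[-2,2]$ be the quantile function of the semicircle law, and set
$$X_1(x)=F\Big(\sum_{i\ge1}2^{-i-1}(1-x_i)\Big).$$
Then $X_1$ is standard semicircular and generates $A$. Hence $M=W^*(X)$.

The semicircle density is at most $1/\pi$. A subinterval of $[-2,2]$ of length $s$ has mass at least $(s/4)^{3/2}$. Indeed, the mass is smallest for $[2-s,2]$, and that mass divided by $s^{3/2}$ is decreasing in $s$. Therefore
$$|F(u)-F(u')|\le4|u-u'|^{2/3}. \tag{4}$$

**Cells.** For $\alpha\in\{\pm1\}^\ell$, let $p_\alpha\in A$ be the indicator that the first $\ell$ coordinates equal $\alpha$. Then $p_\alpha=1_{I_\alpha}(X_1)$ for an interval $I_\alpha$ of mass $2^{-\ell}$. If $G\subset K$ depends only on the first $\ell$ coordinates, put
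$$\Pi_G(z)=\sum_{\alpha\beta\in G}p_\alpha zp_\beta .$$
This is an orthogonal projection on $L^2$, given by a projection of trace $|G|$ in $A\otimes A$. The covariance formula gives
$$\|\Pi_GX_j\|_2^2=\mu(G)\qquad(j\ge2). \tag{5}$$
We will use the sets
$$H_k=\{\omega_k=-1\},\qquad G_k=\{\omega_j=1\text{ for }k\le j<2k\}.$$
They satisfy $|H_k|=\frac12$, $\mu(H_k)=\epsilon_k/2$, $|G_k|=2^{-k}$ and $\mu(G_k)\to1$.

## 3. Perturbing the cumulants of a semicircular family

Let $I$ be a finite set with an involution $e\mapsto\bar e$. For a word $w=e_1\cdots e_r$ write $\bar w=\bar e_r\cdots\bar e_1$. Call a family $(y_e)$ with $y_e^*=y_{\bar e}$ *standard* if its only nonzero free cumulants are $\kappa(y_e,y_{\bar e})=1$. Such a family consists of free semicircular and circular elements.

**Theorem 1.** *Let $c$ be a cyclically invariant function on nonempty words, with $c(\bar w)=\overline{c(w)}$, $c(e)=0$, and*
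$$\sum_{|v|=r-1}|c(ev)|\le100^{-r}\qquad(e\in I,\ r\ge2). \tag{6}$$
*Then there are $y_e\in L(\mathbb F_\infty)$ with $y_e^*=y_{\bar e}$ whose free cumulants are those of a standard family plus $c$.*

It is important that the constant in (6) does not depend on $|I|$.

*Proof.* Let $\phi$ be the unital linear functional on $\mathbb C\langle x_e:e\in I\rangle$ with the prescribed cumulants. It is tracial, and Hermitian for the involution $x_e^*=x_{\bar e}$. We do not yet know that it is positive. There are at most $4^r$ noncrossing partitions of $r$ points, so $|\phi(x_w)|\le5^{|w|}$.

Let $\mathcal P$ be the Banach algebra of power series $f=\sum f_wx_w$ with norm $\|f\|=\sum|f_w|10^{|w|}$. Then $\phi$ has norm one on $\mathcal P$. The operators
$$R_e=(\mathrm{id}\otimes\phi)\partial_e,\qquad R_e'=(\phi\otimes\mathrm{id})\partial_e$$
have norm at most $\frac1{10}\sum_{j\ge0}2^{-j}=\frac15$ on $\mathcal P$.

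Define functionals by $\lambda_\emptyset=\phi$ and $\lambda_{ve}=\lambda_v\circ R_e$. For a monomial $P$, the number $\lambda_{e_1\cdots e_r}(P)$ is the sum of $\prod_i\phi(P_i)$ over all factorizations $P=P_0x_{e_1}P_1\cdots x_{e_r}P_r$. The moment–cumulant recursion and the Leibniz rule give
$$\phi(x_{\bar e}P)=\lambda_e(P)+\sum_vc(\bar ev)\lambda_v(P), \tag{7}$$
$$\lambda_e(fP)=\phi\big((R_e'f)P\big)+\phi(f\,R_eP). \tag{8}$$
Both identities extend to $\mathcal P$ by continuity. By (6),
$$\sum_v|c(ev)|\,12^{|v|}<\tfrac1{500},\qquad\sum_v|c(ev)|\,|v|\,12^{|v|-1}<\tfrac1{500}. \tag{9}$$

*Step 1: a candidate for the conjugate variables.* Given $\xi_e\in\mathcal P$ with $\max_e\|\xi_e-x_{\bar e}\|\le1$, define
$$\xi_\emptyset=1,\qquad\xi_{ve}=\xi_e\xi_v-R_e'\xi_v .$$
The operator $f\mapsto\xi_ef-R_e'f$ has norm at most $12$. So $\|\xi_v\|\le12^{|v|}$, and $\xi_v$ is a Lipschitz function of $(\xi_e)$ with constant $|v|12^{|v|-1}$. By (9) and the contraction principle, there is a solution of
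$$\xi_e=x_{\bar e}-\sum_vc(\bar ev)\,\xi_v,\qquad\|\xi_e-x_{\bar e}\|\le\tfrac1{500}. \tag{10}$$

*Step 2: verification.* Consider the bounded functionals $\mathcal E_v(P)=\phi(\xi_vP)-\lambda_v(P)$, and let $\nu=\max_e\|\mathcal E_e\|$. By (8),
$$\mathcal E_{ve}(P)=\mathcal E_e(\xi_vP)+\mathcal E_v(R_eP).$$
Induction gives $\|\mathcal E_v\|\le|v|12^{|v|-1}\nu$. By (7) and (10), $\mathcal E_e=-\sum_vc(\bar ev)\mathcal E_v$. Hence $\nu\le\nu/500$, so $\nu=0$.

Thus $\phi(\xi_eP)=\lambda_e(P)$. Since $\phi$ is Hermitian and tracial, $\xi_{\bar e}^*$ satisfies the same identity. Put $g_e=\frac12(\xi_{\bar e}+\xi_e^*)-x_e$. Then $g_e^*=g_{\bar e}$, $\|g_e\|\le\frac1{500}$, and
$$\phi\big((x_e+g_e)P\big)=(\phi\otimes\phi)(\partial_{\bar e}P). \tag{11}$$

*Step 3: a stationary diffusion.* Let $(W_e(s))_{s\in\mathbb R}$ be free semicircular and circular Brownian motions in $L(\mathbb F_\infty)$, with $W_e^*=W_{\bar e}$ and $dW_e\,z\,dW_f=\delta_{f,\bar e}\,\tau(z)\,ds$. The process
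$$o_e(s)=\sqrt2\int_{-\infty}^s\exp(u-s)\,dW_e(u)$$
has operator norm $2$. Consider the equation
$$y_e(s)=o_e(s)-\int_{-\infty}^s\exp(u-s)\,g_e(y(u))\,du .$$
On tuples of operator norm at most $3$, each $g_e$ is bounded by $\frac1{500}$ and is $\frac1{500}$-Lipschitz. Picard iteration therefore gives an adapted, norm-continuous solution with $\|y_e(s)\|\le3$ and $y_e^*=y_{\bar e}$. The iterates are covariant under time shifts, so the law $\psi$ of $y(s)$ does not depend on $s$.

We have $dy_e=\sqrt2\,dW_e-(y_e+g_e(y))\,ds$. For $w=e_1\cdots e_r$, put $P_i=x_{e_{i+1}}\cdots x_{e_r}x_{e_1}\cdots x_{e_{i-1}}$. The free Itô formula [BS] and stationarity give
$$r\,\psi(x_w)=\sum_{i=1}^r\Big[(\psi\otimes\psi)(\partial_{\bar e_i}P_i)-\psi(g_{e_i}P_i)\Big]. \tag{12}$$

*Step 4: uniqueness.* By (11) and traciality, $\phi$ also satisfies (12). Let $\Delta\le2$ be the norm of $\phi-\psi$ on $\mathcal P$. Subtract the two equations, using
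$$\phi\otimes\phi-\psi\otimes\psi=(\phi-\psi)\otimes\phi+\psi\otimes(\phi-\psi).$$
This gives $|(\phi-\psi)(x_w)|\le(\frac25+\frac1{500})10^{r-1}\Delta$. Hence $\Delta\le\Delta/10$, and $\phi=\psi$. ∎

## 4. A second explanation of the data

**Proposition 2.** *For each $k\ge0$ there is a Connes-embeddable self-adjoint tuple $Z$ such that, for all $t\ge t_k$, the tuple $Y(t)$ has the same law as*
$$\big(Z_1+\sqrt{t-t_k}\,S_1',\ \ Z_2+\sqrt{v_k+t-t_k}\,S_2',\ \dots,\ Z_n+\sqrt{v_k+t-t_k}\,S_n'\big).$$
*Here $S'$ is a standard semicircular family free from $Z$.*

*Proof.* It suffices to treat $t=t_k$, since larger $t$ only adds free noise to both sides. Write $\ell=\ell_k$ and $D=D_k$. Let $\mathcal D\cong\mathbb C^D$ be spanned by the $p_\alpha$ with $\alpha\in\{\pm1\}^\ell$. Let $E$ be the conditional expectation onto $\mathcal D$, and put
$$b=X_1-EX_1,\qquad\theta=\eta-\eta\circ E .$$
Note that $\eta(\mathcal D)\subset\mathcal D$.

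*Step 1: $b$ and $\theta$ are small.* Write $K=\{\pm1\}^\ell\times K'$. For a function $f$ on $K$, let $\|f\|_{\mathcal W}$ be the maximum over $\alpha$ of the $\ell^1$ norm of the Fourier coefficients of $f(\alpha,\cdot)$. The functions of finite norm form a Banach algebra $\mathcal W$. It contains $\mathcal D$ isometrically, and $E$ is contractive on it.

We have $\mu=(\sigma_k\,d\alpha)\otimes\mu'$, where every nontrivial Fourier coefficient of $\mu'$ has modulus at most $D^{-4}$. The map $\theta$ averages over the first variable and convolves with $\mu'-dx'$ in the second. Therefore
$$\|\theta f\|_{\mathcal W}\le D^{-4}\|f\|_{\mathcal W}. \tag{13}$$

Write $b=\sum_{j\ge0}b_j$, where $b_j$ is the martingale difference of $X_1$ between levels $\ell+j$ and $\ell+j+1$. By (4), $\|b_j\|_\infty\le4\cdot2^{-2(\ell+j)/3}$. Each $b_j(\alpha,\cdot)$ has at most $2^j$ nonzero Fourier coefficients. By Cauchy–Schwarz and Parseval,
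$$\|b\|_{\mathcal W}\le4D^{-2/3}\sum_{j\ge0}2^{-j/6}\le40D^{-2/3}. \tag{14}$$

*Step 2: splitting the cumulants over $\mathcal D$.* This step is algebraic and needs no positivity. Consider the algebra freely generated by $\mathcal W$ and symbols $U_j,V_j$ for $2\le j\le n$. Let $E'$ be the $\mathcal W$-valued expectation whose only nonzero cumulants are
$$\kappa(U_jf,U_j)=\eta(Ef),\qquad\kappa(V_jf,V_j)=\theta(f).$$
Then $(U_j+V_j)_j$ has the same $\mathcal W$-valued moments as $(X_j)_{j\ge2}$.

With respect to $EE'$, the family $U$ is $\mathcal D$-semicircular with covariance $\eta|_{\mathcal D}$, and is free over $\mathcal D$ from $\mathcal W\langle V\rangle$. To see this, expand a mixed moment over noncrossing pairings and fix the pairing of the letters $U$. An innermost pair has the form $U_jzU_j$ with $z\in\mathcal W\langle V\rangle$. The letters $V$ in $z$ must pair among themselves, and summing over those pairings replaces $U_jzU_j$ by $\eta(EE'z)\in\mathcal D$. Iterating gives exactly the moment rule for such a free semicircular family.

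Consequently the $\mathcal D$-valued cumulants of $(b,X_2,\dots,X_n)$ are $\kappa^0+\kappa^1$, where:

- $\kappa^0$ consists only of the covariance $\eta|_{\mathcal D}$ in each coordinate $j\ge2$;
- $\kappa^1$ denotes the $\mathcal D$-valued cumulants of $(V_1,V_2,\dots,V_n)$, with $V_1:=b$.

Take a word with $r_1$ letters $b$, with $r_2$ letters from $V_2,\dots,V_n$, and with coefficients in the unit ball of $\mathcal D$. It has at most $2^{r_2}$ noncrossing pairings, and each uses $\theta$ exactly $r_2/2$ times. By (13) and (14), its $\mathcal D$-valued moment has norm at most $(40D^{-2/3})^{r_1}(2D^{-2})^{r_2}$.

Möbius inversion on $r=r_1+r_2$ points has at most $4^r$ terms, with coefficients of modulus at most $4^r$. So the corresponding cumulant satisfies
$$\|\kappa^1\|\le(640D^{-2/3})^{r_1}(32D^{-2})^{r_2}. \tag{15}$$

*Step 3: passing to matrix entries.* Let $I=\{(j,\alpha,\beta):1\le j\le n,\ \alpha,\beta\in\{\pm1\}^\ell\}$, with involution $(j,\alpha,\beta)\mapsto(j,\beta,\alpha)$. Call $w=e_1\cdots e_r$ a *closed walk* if $e_i=(j_i,\alpha_i,\alpha_{i+1})$ with $\alpha_{r+1}=\alpha_1$. For a closed walk, define $c(w)$ by
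$$\kappa^1(p_{\alpha_1}V_{j_1}p_{\alpha_2},\dots,p_{\alpha_r}V_{j_r}p_{\alpha_1})=(t_k/D)^{r/2}\,c(w)\,p_{\alpha_1}.$$
Set $c(w)=0$ for all other words. These numbers determine $\kappa^1$.

Both $\kappa^0+\kappa^1$ and $\kappa^0$ are cumulants of self-adjoint tuples in tracial algebras, and all $p_\alpha$ have the same trace. Hence $c$ is cyclically invariant and $c(\bar w)=\overline{c(w)}$. Also $c(e)=0$, because $EE'V_j=0$ for all $j$.

Since $b$ commutes with $\mathcal D$, we have $c(w)=0$ whenever $w$ contains a letter $(1,\alpha,\beta)$ with $\alpha\ne\beta$. So a contributing walk has one possible step with $j=1$ from each vertex, and at most $nD$ steps with $j\ge2$. Using $\sqrt{D/t_k}=D^{7/12}$, (15) and (3), we get
$$\sum_{|v|=r-1}|c(ev)|\le\big(640D^{-1/12}+32nD^{-5/12}\big)^r\le100^{-r}.$$
Let $(y_e)$ be given by Theorem 1. Take standard families $(y_e')$ and $(y_e'')$, with the three families free from one another, all in $L(\mathbb F_\infty)$.

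*Step 4: reassembling.* Identify $\mathcal D$ with the scalar diagonal matrices in $M_D(L(\mathbb F_\infty))$. Define self-adjoint matrices by
$$(Y_j')_{\alpha\beta}=\sqrt{\tfrac{t_k}D}\,y_{(j,\alpha,\beta)},\qquad(U_j')_{\alpha\beta}=\sqrt{\tfrac{\sigma_k(\alpha\beta)-v_k}D}\,y'_{(j,\alpha,\beta)},\qquad(S_j')_{\alpha\beta}=\tfrac1{\sqrt D}\,y''_{(j,\alpha,\beta)}.$$
Put $Z_1=EX_1+Y_1'$, and $Z_j=Y_j'+U_j'$ for $j\ge2$. The tuple $Z$ is Connes-embeddable, and $S'$ is a standard semicircular family free from it.

We use the following fact about R-cyclic matrices [NSS]. Suppose the scalar cumulants of the entries of matrices $T_j$ vanish except on closed walks. Then their $\mathcal D$-valued cumulants are given by
$$\kappa^{\mathcal D}(p_{\alpha_1}T_{j_1}p_{\alpha_2},\dots,p_{\alpha_r}T_{j_r}p_{\alpha_1})=\kappa\big((T_{j_1})_{\alpha_1\alpha_2},\dots,(T_{j_r})_{\alpha_r\alpha_1}\big)\,p_{\alpha_1}.$$
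So $Y'$ has cumulants $\kappa^1$, plus the covariance $t_k\tau$ in each coordinate. Since $p_\alpha\eta(p_\beta)=D^{-1}\sigma_k(\alpha\beta)p_\alpha$, adding $U_j'+\sqrt{v_k}\,S_j'$ for $j\ge2$ adds exactly $\kappa^0$.

Therefore $(Z_1,\,Z_2+\sqrt{v_k}S_2',\dots,Z_n+\sqrt{v_k}S_n')$ has the same $\mathcal D$-valued cumulants as $X+\sqrt{t_k}\,S$, and hence the same law. ∎

The tuples $Y(t_k)$ are thus embeddable, and they converge to $X$ in norm. **Hence $M$ is Connes-embeddable.**

## 5. The Fisher information

Let $\xi_i=t^{-1/2}E_tS_i$ be the conjugate variables of $Y=Y(t)$, and set $\zeta_i=\xi_i-Y_i/(1+t)$. Since $\tau(\xi_iY_i)=1$ and $\|Y_i\|_2^2=1+t$,
$$\|\zeta_i\|_2^2=\|\xi_i\|_2^2-\frac1{1+t}\le\frac1{t^2}. \tag{16}$$
Put $m(t)=\max_{j\ge2}\|\zeta_j\|_2^2$. The norms of conjugate variables depend only on the law. So (2), applied to the tuple in Proposition 2, gives
$$m(t)\le\frac1{v_k+t-t_k}-\frac1{1+t}\qquad(t\ge t_k). \tag{17}$$
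The first coordinate is controlled by the others, through invariance under unitary conjugation.

**Lemma 3.** *For all $t>0$,*
$$\Phi^*(Y(t))-\frac n{1+t}\le n\,m(t)+17\,\big(n^2m(t)\big)^{1/3}\,t^{-2/3}.$$

*Proof.* We first recall Voiculescu's identity $\sum_i[\xi_i,Y_i]=0$. For a monomial $P$ in $Y$,
$$\sum_i\tau([\xi_i,Y_i]P)=\sum_i\sum_{P=P'Y_iP''}\big(\tau(P'Y_i)\tau(P'')-\tau(P')\tau(Y_iP'')\big),$$
and this sum telescopes to zero. Hence $\sum_i[\zeta_i,Y_i]=0$. Since $\|Y_i\|=2\sqrt{1+t}$,
$$\|[\zeta_1,Y_1]\|_2^2\le16n^2(1+t)\,m(t).$$

The element $T=(S_1-\sqrt tX_1)/\sqrt{1+t}$ is standard semicircular and free from $Y_1$. A direct computation gives $\zeta_1=(t(1+t))^{-1/2}E_tT$.

For $s>0$, let $\Pi$ be the spectral projection of the self-adjoint operator $z\mapsto[Y_1,z]$ on $L^2$ for the interval $[-s\sqrt{1+t},\,s\sqrt{1+t}]$. It commutes with $E_t$. By freeness, $\|\Pi T\|_2^2$ is the probability that two independent standard semicircle samples differ by at most $s$. This is at most $2s/\pi\le s$. Therefore
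$$\|\zeta_1\|_2^2=\|\Pi\zeta_1\|_2^2+\|(1-\Pi)\zeta_1\|_2^2\le\frac st+\frac{16n^2m(t)}{s^2}.$$
Take $s=(n^2m(t)\,t)^{1/3}$, or let $s\to0$ if $m(t)=0$. Then sum (16) over $i$. ∎

**Parameters for Theorem A.** Take $L=10$, and choose $a$ so that $\gamma:=12a$ satisfies $\gamma<1$ and $n\gamma<\varepsilon$. Every $t\le t_0$ lies in some $[t_k,t_{k-1}]$ with $k\ge1$, and then
$$v_k\ge D_{k-1}^{-2a}=t_{k-1}^{\gamma}\ge t^\gamma. \tag{18}$$

*Proof of Theorem A(1).* By (17) and (18), $m(t)\le t^{-\gamma}$ for $t\le t_0$, and $m(t)\le t_0$ for $t\ge t_0$. Apply Lemma 3 for $t\le t_0^{-1/2}$ and (16) for larger $t$. This gives
$$\int_0^\infty\Big(\Phi^*(Y(t))-\frac n{1+t}\Big)dt\le\int_0^{t_0}\big(nt^{-\gamma}+17n^{2/3}t^{-(2+\gamma)/3}\big)dt+2nt_0^{1/2}+51n^{2/3}t_0^{1/6}.$$
Since $\gamma<1$, the right side tends to $0$ as $\ell_0\to\infty$. Choose $\ell_0$ so that it is less than $\varepsilon$. Finiteness of the integral gives $\delta^*=n$, and then $\delta^\star=n$ by (1). ∎

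## 6. The microstates

We keep the parameters of Theorem A, and use the following standard continuity fact. Suppose bounded matrix tuples $(a_1,\dots,a_n)$ converge in law to a tuple whose first coordinate has no atoms. Then the spectral projections of $a_1$ for fixed intervals converge in law jointly with the tuple. This follows by approximating indicators by continuous functions in $L^2$.

### 6.1. Proof that $h(M)=0$ and $\delta_0(X)=1$

Fix diagonal matrices $\Lambda_N$ of norm at most $2$ that converge in law to $X_1$. Consider microstates for $X$ of the form $(\Lambda_N,a_2,\dots,a_n)$, with cutoff $3$. By definition [H], $h(M)$ is the supremum over radii of the infimum over accuracies of
$$\limsup_NN^{-2}\log(\text{covering number of this set in }\|\cdot\|_2).$$

Fix $r>0$. By (5), for all large $k$ we have $\|X_j-\Pi_{G_k}X_j\|_2<r$ for $j\ge2$. Form the analogue of $\Pi_{G_k}$ from the spectral projections of $\Lambda_N$. For large $N$, its range in the Hermitian matrices has real dimension at most $2^{1-k}N^2$. By the continuity fact, each $a_j$ in a sufficiently accurate microstate lies within $r$ of this range.

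So these microstates are covered by at most $(1+6/r)^{n2^{1-k}N^2}$ balls of radius $2r$ in the norm $\max_j\|a_j\|_2$. Letting $k\to\infty$ gives $h(M)\le0$. Equality holds because microstates exist.

If $h(M)<\infty$, then $M$ is strongly 1-bounded, and every finite generating tuple has $\delta_0\le1$ [Ju2, H]. Every generating tuple of a diffuse embeddable algebra has $\delta_0\ge1$ [Ju1]. Hence $\delta_0(X)=1$.

### 6.2. Proof that $\chi(X)=-\infty$ and $\delta(X)<n$

Fix $k$. The set $H_k$ is a union of cells of level $10\ell_k$, and there are $B=D_k^{10}$ such cells in all. Let $0\le t\le B^{-18}$.

The element $\tilde Y_1=Y_1/\sqrt{1+t}$ is standard semicircular, and $\|\tilde Y_1-X_1\|_2\le\sqrt t$. Put $\tilde p_\alpha=1_{I_\alpha}(\tilde Y_1)$. Approximate $1_{I_\alpha}$ by a $[0,1]$-valued, $s^{-1}$-Lipschitz function that agrees with it outside two intervals of length $s$. Functional calculus preserves Lipschitz constants in $\|\cdot\|_2$, so
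$$\|\tilde p_\alpha-p_\alpha\|_2\le\inf_{s>0}\big(2\sqrt s+\sqrt t/s\big)\le3t^{1/6}.$$
Let $\tilde\Pi$ be the analogue of $\Pi_{H_k}$ built from the $\tilde p_\alpha$. By (5), for $j\ge2$,
$$\|\tilde\Pi Y_j\|_2\le\sqrt{\epsilon_k}+12B^2t^{1/6}+\sqrt t\le\sqrt{\epsilon_k}+13/B\le2\sqrt{\epsilon_k}.$$

Now take an accurate microstate $(a_1,\dots,a_n)$ for $Y(t)$. The spectral projections of $a_1$ split the Hermitian matrices into two orthogonal subspaces, each of dimension $(\frac12+o(1))N^2$. Here $o(1)$ tends to zero as the accuracy increases. For $j\ge2$, the two components of $a_j$ have $\|\cdot\|_2$-norms at most $3\sqrt{\epsilon_k}$ and $2$ respectively.

A $\|\cdot\|_2$-ball of radius $r$ in dimension $\lambda N^2$ has volume at most $(2\pi er^2/(\lambda N))^{\lambda N^2/2}$. Integrating over $a_1$, we obtain
$$\chi(Y(t))\le C_n-\frac{(n-1)a}4\log D_k\qquad(0\le t\le D_k^{-180}), \tag{19}$$
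where $C_n$ depends only on $n$.

Taking $t=0$ and $k\to\infty$ gives $\chi(X)=-\infty$. For $D_{k+1}^{-180}\le t\le D_k^{-180}$ we have $|\log\sqrt t|\le900\log D_k$. Hence
$$\delta(X)\le n-\frac{(n-1)a}{3600}<n .$$

### 6.3. Proof that $\delta(X)>n-\varepsilon$

Let $t\ge t_k$. By Proposition 2, $Y(t)$ has the law of
$$(Z_1',\,Z_2+\sqrt sS_2',\dots,Z_n+\sqrt sS_n'),\qquad s\ge v_k,$$
where $Z'=(Z_1',Z_2,\dots,Z_n)$ is embeddable and free from $S_2',\dots,S_n'$.

The tuple $Z'$ has microstates of any accuracy in all large dimensions. Any two accurate microstates of the single variable $Z_1'$ are close in $\|\cdot\|_2$ after a unitary conjugation. So every sufficiently accurate microstate $a_1$ of $Z_1'$ extends to a microstate $(a_1,z_2,\dots,z_n)$ of $Z'$ of prescribed accuracy.

Add independent GUE matrices of variance $s$ to the $z_j$. Asymptotic freeness holds for every bounded deterministic sequence converging in law, and GUE norms are bounded with high probability. So for large $N$, uniformly in $a_1$, the result is a microstate for $Y(t)$ of prescribed accuracy with probability at least $\frac12$.

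The Gaussian density is at most $(N/(2\pi s))^{(n-1)N^2/2}$. Hence the fibre over $a_1$ of the microstate space of $Y(t)$ has volume at least $\frac12(2\pi s/N)^{(n-1)N^2/2}$. Since $Z_1'$ is semicircular of variance $1+t$, Fubini's theorem gives
$$\chi(Y(t))\ge\frac12\log(2\pi e)+\frac{n-1}2\log(2\pi v_k)\qquad(t\ge t_k). \tag{20}$$
By (18), $\delta(X)\ge n-(n-1)\gamma>n-\varepsilon$. This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Take $a=350$ and $L=5000$. By (17),
$$t_k\,m(t_k)\le t_k/v_k\le D_{k-1}^{700-5000/6}\longrightarrow0 .$$
Lemma 3 then gives $t_k\Phi^*(Y(t_k))\to0$, so $\delta^\star(X)=n$.

Put $B=D_k^{10}$, so that $\epsilon_k=B^{-35}$. We claim that for large $k$,
$$t\,\Phi^*(Y(t))\ge\tfrac1{1000}\qquad(B^{-34}\le t\le B^{-33}). \tag{21}$$
Granting this, let $D_{k+1}^{-340}\le t\le D_k^{-340}$. Then $\int_t^1\Phi^*(Y(s))\,ds\ge\frac1{100}\log D_k$ and $|\log t|\le340L\log D_k$. So $\delta^*(X)\le n-1/(34000L)<n$, which proves the theorem.

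To prove (21), we construct a function of the data that is correlated with the noise. Below, $X,Y,S$ denote the first two coordinates, and $C$ and all implied constants are absolute.

For each cell $\alpha$ of level $10\ell_k$, the interval $I_\alpha$ has length at least $\pi/B$. Choose a smooth $f_\alpha:\mathbb R\to[0,1]$ supported in $I_\alpha$ and equal to $1$ on a set of semicircle mass at least $1/(2B)$, with $\|f_\alpha^{(i)}\|_\infty\le CB^i$ for $i\le3$. Then $\int(1+s^2)|\hat f_\alpha(s)|\,ds\le CB^3$. Define
$$P(y)=\sum_{\alpha\beta\in H_k}f_\alpha(y_1)\,y_2\,f_\beta(y_1)$$
on self-adjoint pairs of norm at most $4$.

By Fourier inversion and Duhamel's formula, the derivative of $P$ extends to an operator $J(y)=(J_1(y),J_2(y)):(L^2)^2\to L^2$. It is built from left and right multiplications by elements of $C^*(y)$, and satisfies
$$\|J(y)\|\le CB^8,\qquad\|J(y)-J(y')\|\le CB^8\max_i\|y_i-y_i'\| .$$
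We have $P(X)=J_2(X)X_2$ and $0\le J_2(X)\le\Pi_{H_k}$, so $\|P(X)\|_2^2\le\epsilon_k$. Therefore, in $L^2$,
$$t^{-1/2}P(Y)=J(X)S+O\big(\sqrt{\epsilon_k/t}+B^8\sqrt t\big).$$

Let $Q=J^*(1+JJ^*)^{-1}$. This is a corner of $\operatorname{Re}(\mathcal J+i)^{-1}$, where $\mathcal J$ is the self-adjoint block matrix with off-diagonal entries $J$ and $J^*$. So $\|Q\|\le1$, and $Q$ is a 1-Lipschitz function of $J$.

The operators $J(Y)$ and $J(Y)^*$ commute with $E_t$. Hence both coordinates of $u=t^{-1/2}Q(Y)P(Y)$ lie in the range of $E_t$. For $t$ as in (21),
$$u=Q(X)J(X)S+O\big(\sqrt{\epsilon_k/t}+B^{16}\sqrt t\big)=Q(X)J(X)S+O(B^{-1/2}).$$

Now evaluate all operators at $X$. The vectors $S_1$ and $S_2$ generate orthogonal copies of the coarse $M$-bimodule $L^2(M)\otimes L^2(M)$. Using the trace property and $JJ^*\ge J_2^2$, we get
$$\langle QJS,S\rangle=(\tau\otimes\tau)\big(JJ^*(1+JJ^*)^{-1}\big)\ge(\tau\otimes\tau)\big(J_2^2(1+J_2^2)^{-1}\big)\ge\tfrac1{16}.$$
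The last inequality holds because $J_2$, as a function on $K\times K$, equals $1$ on a set of measure at least $\frac18$.

Also $\|QJS\|_2\le\sqrt2$. Since $\langle u,S\rangle=\langle u,E_tS\rangle$, Cauchy–Schwarz gives
$$t\,\Phi^*(Y(t))\ge\|E_tS_1\|_2^2+\|E_tS_2\|_2^2\ge\tfrac1{512}-o(1).$$
This proves (21). ∎

## 8. Proof of Corollary C

(a) By (20), $\chi(Y(t))$ is finite for $t>0$. By (19), it tends to $-\infty$ as $t\to0$. On the other hand,
$$\chi^*(Y(t))=\chi^*(X)+\frac12\int_0^t\Phi^*(Y(s))\,ds$$
is finite and at least $\chi^*(X)$.

(b) The bound on the entropies is Theorem A(1). We recall the definition of $i^*$ from [V6]. Let $u_t$ be a free unitary Brownian motion, free from $M$, so that $\tau(u_t)=e^{-t/2}$. Put $y=u_tX_2u_t^*$. Let $\mathrm d$ be the derivation that vanishes on $A$ and satisfies $\mathrm dz=z\otimes1-1\otimes z$ for $z\in W^*(y)$. Then $i^*=\frac12\int_0^\infty\varphi^*(t)\,dt$, where $\varphi^*(t)\in[0,\infty]$ is the squared norm of the functional $(\tau\otimes\tau)\circ\mathrm d$ with respect to $\|\cdot\|_2$.

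We have $E_My=e^{-t}X_2$, and $y-E_My$ lies in a multiple of the coarse $M$-bimodule. Since $|G_k|\to0$ and $\mu(G_k)\to1$, the elements $z_k=\Pi_{G_k}y$ converge to $e^{-t}X_2$ in $L^2$. Moreover $\|\mathrm dz_k\|_2\le4|G_k|^{1/2}\to0$.

Put $P_k=[z_k,y]$. The Leibniz rule gives
$$(\tau\otimes\tau)(\mathrm dP_k)=2\tau(z_ky)+o(1)\longrightarrow2e^{-2t},$$
while
$$\lim_k\|P_k\|_2\le4e^{-t}\|X_2-y\|_2\le4e^{-t}\sqrt{2t}.$$
Hence $\varphi^*(t)\ge e^{-2t}/(8t)$, which is not integrable at $0$. ∎

## References

- [BCG] P. Biane, M. Capitaine, A. Guionnet, Large deviation bounds for matrix Brownian motion, *Invent. Math.* 152 (2003).
- [BS] P. Biane, R. Speicher, Stochastic calculus with respect to free Brownian motion and analysis on Wigner space, *Probab. Theory Related Fields* 112 (1998).
- [BV] H. Bercovici, D. Voiculescu, Superconvergence to the central limit and failure of the Cramér theorem for free random variables, *Probab. Theory Related Fields* 103 (1995).
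- [CS] A. Connes, D. Shlyakhtenko, $L^2$-homology for von Neumann algebras, *J. Reine Angew. Math.* 586 (2005).
- [D] Y. Dabrowski, A Laplace principle for Hermitian Brownian motion and free entropy I, arXiv:1604.06420.
- [GM] A. Guionnet, É. Maurel-Segala, Combinatorial aspects of matrix models, *ALEA* 1 (2006).
- [GS] A. Guionnet, D. Shlyakhtenko, Free diffusions and matrix models with strictly convex interaction, *Geom. Funct. Anal.* 18 (2009).
- [H] B. Hayes, 1-bounded entropy and regularity problems in von Neumann algebras, *Int. Math. Res. Not.* (2018).
- [J1] D. Jekel, An elementary approach to free entropy theory for convex potentials, arXiv:1805.08814.
- [J2] D. Jekel, On counterexamples to the unification of free entropy, arXiv:2610.27243.
- [Ju1] K. Jung, The free entropy dimension of hyperfinite von Neumann algebras, *Trans. Amer. Math. Soc.* 355 (2003).
- [Ju2] K. Jung, Strongly 1-bounded von Neumann algebras, *Geom. Funct. Anal.* 17 (2007).
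- [MiS] J. Mingo, R. Speicher, *Free Probability and Random Matrices*, Springer, 2017.
- [MS] B. Major, D. Shlyakhtenko, Establishing strong 1-boundedness via non-microstates free entropy techniques, arXiv:2510.07558.
- [NSS] A. Nica, D. Shlyakhtenko, R. Speicher, R-cyclic families of matrices in free probability, *J. Funct. Anal.* 188 (2002).
- [O1] OpenAI, A finite-entropy separation of microstates and nonmicrostates free entropy, preprint, September 2026, github.com/openai/math.
- [O2] OpenAI, An isomorphism of the free group factors, preprint, September 2026, github.com/openai/math.
- [PBM] F. Pourkamali, J. Barbier, N. Macris, Matrix inference in growing rank regimes, arXiv:2306.01412.
- [S] D. Shlyakhtenko, $A$-valued semicircular systems, *J. Funct. Anal.* 166 (1999).
- [V2, V3, V5, V6] D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory: II, *Invent. Math.* 118 (1994); III, *Geom. Funct. Anal.* 6 (1996); V, *Invent. Math.* 132 (1998); VI, *Adv. Math.* 146 (1999).
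- [Vs] D. Voiculescu, Free entropy, *Bull. London Math. Soc.* 34 (2002), arXiv:math/0103168.
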